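# The David–Semmes theorem in Heisenberg and Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Ahlfors $k$-regular subsets of an arbitrary Carnot group, we prove the equivalence of three properties: big pieces of Lipschitz images of $\mathbb R^k$, a Carleson condition on flatness, and $L^2$-boundedness of singular integrals. In the Heisenberg group $\mathbb H^n$ we also treat the dimensions $n+2\le k\le 2n+1$, where we prove that the geometric lemma for vertical planes implies boundedness of singular integrals. In particular, for $n\ge2$ the Riesz transform is bounded on every intrinsic Lipschitz graph of codimension one in $\mathbb H^n$.

## 1. Introduction

### Setting

We identify a Carnot group $G$ with its Lie algebra $V_1\oplus\dots\oplus V_s$, and fix a Euclidean norm $|\cdot|$ making the layers orthogonal. Let $\pi:G\to V_1$ be the projection, $\delta_r$ the dilations, and $d$ the Carnot–Carathéodory metric. Put
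$$\|p\|=\Big(\sum_i|p_i|^{2s!/i}\Big)^{1/(2s!)}\approx d(0,p),\qquad \nu(p)=\operatorname{dist}_{\rm Eucl}\big(\delta_{1/\|p\|}p,\;V_1\big).$$
In $\mathbb H^n=\mathbb R^{2n}\times\mathbb R$ the product is $(z,t)(z',t')=(z+z',t+t'+\frac12\omega(z,z'))$.

Let $k\ge1$ be an integer. A closed set $E\subset G$ is *$k$-regular* if $\mu=\mathcal H^k|_E$ satisfies $\mu(B(x,r))\approx r^k$ for $x\in E$ and $0<r\le\operatorname{diam}E$. It has *big pieces of Lipschitz images* (BPLI) if, with uniform constants, each such ball contains a set of $\mu$-measure $\gtrsim r^k$ that is a Lipschitz image of a subset of a ball of radius $r$ in $\mathbb R^k$. By [Sc], one may equivalently require bi-Lipschitz images.

A function $\varphi(x,r)\ge0$ is *Carleson* if $\int_0^R\int_{B(x_0,R)}\varphi\,d\mu\frac{dr}r\lesssim R^k$ for all $x_0\in E$ and $R>0$. Define
$$\beta_m(x,r)^2=\inf_L\ r^{-k-2}\int_{B(x,r)}\operatorname{dist}(\pi y,L)^2\,d\mu(y),$$
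where $L$ ranges over affine subspaces of $V_1$ of dimension at most $m$.

A *$k$-kernel* is a function $K\in C^\infty(G\setminus\{0\})$ such that $\{r^kK\circ\delta_r\}_{r>0}$ is bounded in $C^\infty(\{\frac12\le\|p\|\le2\})$. It is *bounded on $L^2(\mu)$* if the operators
$$T_\epsilon f(x)=\int_{d(x,y)>\epsilon}K(x^{-1}y)f(y)\,d\mu(y)$$
are bounded uniformly in $\epsilon>0$. We write $T_*f=\sup_\epsilon|T_\epsilon f|$.

### Results

**Theorem A.** *For a $k$-regular set $E$ in any Carnot group, the following are equivalent.*

* *(a) $E$ has BPLI.*
* *(b) $\beta_k^2$ is Carleson, and for all balls $B$ of radius $R$,*
$$\iint_{B\times B}\frac{\nu(x^{-1}y)^2}{d(x,y)^k}\,d\mu(x)\,d\mu(y)\lesssim R^k.\tag{1.1}$$
* *(c) Every $k$-kernel whose restriction to $V_1$ is odd is bounded on $L^2(\mu)$.*

In $\mathbb H^n$ this can be expressed through horizontal $k$-planes $\mathbb V$, that is, left cosets of isotropic $k$-dimensional subspaces.

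**Corollary A′.** *Let $k\le n$. A $k$-regular set in $\mathbb H^n$ has BPLI if and only if the following function is Carleson:*
$$\widehat\beta(x,r)^4=\inf_{\mathbb V}\ r^{-k}\int_{B(x,r)}\Big[\frac{\operatorname{dist}(\pi y,\pi\mathbb V)^2}{r^2}+\frac{d(y,\mathbb V)^4}{r^4}\Big]d\mu(y).$$

For $k\ge n+2$ the flat models in $\mathbb H^n$ are the vertical subgroups $P=W\times\mathbb R$ with $\dim W=k-2$. Call a $k$-kernel *balanced* if $\int_PK(p)\eta(\|p\|)\,dp=0$ for all such $P$ and all $\eta\in C_c(0,\infty)$. Odd kernels are balanced. So are *horizontally odd* kernels, meaning $K(-z,t)=-K(z,t)$.

**Theorem B.** *Let $n+2\le k\le2n+1$ and let $E\subset\mathbb H^n$ be $k$-regular. If $\beta_{k-2}^2$ is Carleson, then every balanced $k$-kernel is bounded on $L^2(\mu)$.*

In exactly this range of $k$, Hoffman and Jaye [HJ] proved the opposite implication, from boundedness of the horizontally odd singular integrals to the Carleson condition. Thus singular integrals and geometric lemmas characterize each other in $\mathbb H^n$ for all integers $1\le k\le 2n+1$ other than $n+1$. We make no claim about a vertical theory for $k=n+1$.

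Chousionis, Li and Young [CLY1] proved that $\beta_{2n-1}^2$ is Carleson on every codimension-one intrinsic Lipschitz graph in $\mathbb H^n$ when $n\ge2$. The Riesz kernel $\nabla_{\mathbb H}(|z|^4+16t^2)^{-n/2}$ is horizontally odd. Theorem B therefore gives the first assertion below.

**Corollary C.** *Let $n\ge2$ and let $\Gamma\subset\mathbb H^n$ be an intrinsic Lipschitz graph of codimension one. The Riesz transform is bounded on $L^2(\mathcal H^{2n+1}|_\Gamma)$. No compact set that meets $\Gamma$ in positive $\mathcal H^{2n+1}$-measure is removable for Lipschitz harmonic functions.*

The second assertion follows from the first by a criterion of [CFO, CLZ1]. If a nonzero measure satisfies $\mu(B(x,r))\lesssim r^{2n+1}$, has support of locally finite $\mathcal H^{2n+1}$-measure, and has $L^2$-bounded Riesz transform, then its support is not removable.

### Previous results

For $G=\mathbb R^N$, Theorem A is the theorem of David and Semmes [DS1]. Bate, Hyde and Schul [BHS] characterized BPLI in metric spaces by Gromov–Hausdorff approximation.

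In $\mathbb H^n$, Hahlomaa [Ha] proved that a square Carleson condition for horizontal planes implies BPLI. That condition is not necessary [Ju, FPZ]. Fässler, Pinamonti and Zambanini [FPZ] weakened it and obtained the "if" part of Corollary A′. In the other direction, Chen, Fässler and Zambanini [CFZ] proved geometric lemmas for intrinsic Lipschitz graphs, with exponent $4$ when $k\in\{1,n\}$, and characterized the sets with corona decompositions by such graphs. Corollary A′ gives exponent $4$ for all $k\le n$ and all sets with BPLI.

For $k=1$, Li [Li] proved a traveling salesman theorem in all Carnot groups. Fässler and Orponen [FO1] bounded odd and horizontally odd kernels on regular curves in $\mathbb H^1$. There, boundedness of the kernel $\nu^2/\|\cdot\|$ characterizes the $1$-regular subsets of regular curves [FO1, CLZ2]. In general Carnot groups, cancellative kernels had been treated on $C^{1,\alpha}$ curves [CLZi]. Question 1 of [FO1] asks whether a smooth $(-1)$-homogeneous kernel that is bounded on horizontal lines is bounded on regular curves. Such a kernel is odd on $V_1$, so Theorem A answers this affirmatively in every Carnot group.

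In codimension one, boundedness of the Riesz transform was known under extra regularity [CFO, FO2, CLZ1]. It fails on some intrinsic Lipschitz graphs in $\mathbb H^1$ [CLY2], so the boundedness assertion of Corollary C needs $n\ge2$.

### Method

Using flatness to estimate $T1$ goes back to Jones [Jo1] and Tolsa [To]. Our kernels need not be antisymmetric, so the usual source of orthogonality is missing. We instead expand each scale of $T1$ around a flat model, as is done for special graphs in [CLY2]. The quadratic remainder is summable, and the main task is to find orthogonality in the linear term. On curves we write it as a martingale transform (§3). On vertical graphs we take a combination of dilates of the kernel that turns it into a tangential divergence with small flux (§6).

## 2. Tools

A measure has *$k$-growth* if $\mu(B(x,r))\lesssim r^k$ for all $x$ and $r$. Put $M_\mu f(x)=\sup_rr^{-k}\int_{B(x,r)}|f|\,d\mu$. If $\mu$ and $\sigma$ have $k$-growth, the $5r$-covering lemma and interpolation give
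$$\|M_\mu f\|_{L^2(\sigma)}\lesssim\|f\|_{L^2(\mu)}.\tag{2.1}$$
Changing a truncation to a comparable one, smooth or sharp, costs only a maximal function.

The support of a regular measure has nested Borel partitions $\mathcal D_j$ into dyadic cubes [Ch]. For $Q\in\mathcal D_j$ put $r_Q=2^j$. Then $\operatorname{diam}Q\le r_Q$, and $Q$ contains the part of the support in a ball $B(x_Q,cr_Q)$ with $x_Q\in Q$. If the support is bounded, the top generation is a single cube. Cubes of different generations count as different.

Fix $0\le\eta\in C_c^\infty(\frac12,2)$ with $\sum_j\eta(2^{-j}r)=1$. For a $k$-kernel $K$ and a measure $\mu$ with $k$-growth, put
$$K_j=K\,\eta(2^{-j}\|\cdot\|),\qquad F_j^\mu(x)=\int K_j(x^{-1}y)\,d\mu(y).$$
Then $|F_j^\mu|\lesssim1$ and $\operatorname{Lip}F_j^\mu\lesssim2^{-j}$ on $G$.

We use the following known results.

**(T1)** [DJS, Ch]. Let $\mu$ be $k$-regular. Suppose that $\kappa_j(x,y)$ vanishes unless $d(x,y)\approx2^j$, that $|\kappa_j|\lesssim2^{-jk}$, and that $\operatorname{Lip}\kappa_j\lesssim2^{-j(k+1)}$. Suppose that
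$$\int_Q\Big|\sum_{j=i}^l\int\kappa_j(x,y)\,d\mu(y)\Big|\,d\mu(x)\lesssim\mu(Q)\qquad(i\le l,\ Q\in\mathcal D_l),$$
and likewise for the transposed kernels. Then $\sum_j\kappa_j$ is bounded on $L^2(\mu)$.

**(NTV)** [NTV, HLYY]. If $\sigma$ has $k$-growth and $K$ is bounded on $L^2(\sigma)$, then $T_*$ is bounded on $L^2(\sigma)$ and maps finite measures on $G$ boundedly into $L^{1,\infty}(\sigma)$.

**(DS)** [Da, DS1]. In $\mathbb R^N$, odd $k$-kernels are bounded on $k$-dimensional Lipschitz graphs. Conversely, let $\sigma$ be $k$-regular in $\mathbb R^N$, and suppose that $\beta_k^2$ is Carleson or that all odd $k$-kernels are bounded. Then, for each $\epsilon>0$, every ball of radius $r$ contains a set that is bi-Lipschitz to a subset of $\mathbb R^k$ and misses at most $\epsilon r^k$ of the measure of the ball. The bi-Lipschitz constant depends only on $\epsilon$ and the constants in the hypotheses.

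The next lemma is the usual John–Nirenberg–Strömberg argument; compare [DS2]. Given functions $F_j$, write $S_l^*=\sup_{i\le l}|\sum_{j=i}^lF_j|$.

**Lemma 1.** *Let $\sigma$ be regular. Suppose $|F_j|\lesssim1$, and $\operatorname{osc}_QF_j\lesssim2^{i-j}$ for $Q\in\mathcal D_i$, $i\le j$. Suppose there are $N,\theta>0$ such that $\sigma(R\cap\{S_l^*\le N\})\ge\theta\sigma(R)$ for all $l$ and $R\in\mathcal D_l$. Then $\int_R(S_l^*)^2d\sigma\lesssim\sigma(R)$.*

*Proof.* Restrict to finitely many generations, and let $M<\infty$ be the supremum of the normalized $L^2(R)$ norms in question. In $R\in\mathcal D_l$, select the maximal cubes $Q\in\mathcal D_{i(Q)}$ on which $|\sum_{j=i(Q)}^lF_j|>N$ everywhere. Their total measure is at most $(1-\theta)\sigma(R)$. The size and oscillation bounds give
$$S_l^*\le N+C+\sum_Q1_QS^*_{i(Q)-1}\quad\text{on }R.$$
Hence $M\le N+C+(1-\theta)^{1/2}M$. ∎

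**Lemma 2.** *Let $\sigma$ be $k$-regular and let $\mu$ have $k$-growth. Suppose that each cube $R$ of $\sigma$ contains a set $F$ with $\sigma(F)\gtrsim\sigma(R)$ such that $K$ is bounded on $L^2(\sigma|_F)$, uniformly in $R$. Then, for $F_j=F_j^\mu$ and $R\in\mathcal D_l$, we have $\int_R(S_l^*)^2d\sigma\lesssim\sigma(R)$.*

*Proof.* On $R$ we have $S_l^*\le C+T_*(\mu|_{B(x_R,Cr_R)})$. By (NTV), $S_l^*\le N$ on half of $F$ when $N$ is large. Apply Lemma 1. ∎

## 3. Lipschitz curves

**Proposition 3.** *Let $\gamma:\mathbb R\to G$ be Lipschitz, and put $g_h(t)=\delta_{1/h}(\gamma(t)^{-1}\gamma(t+h))$. Let $\Phi(h,p)$ be smooth on $(0,\infty)\times G$ and vanish for $p\in V_1$. Suppose that each $(h\partial_h)^a\partial_p^b\Phi$ is bounded for bounded $p$, uniformly in $h$. Then the operators*
$$f\mapsto\int_\epsilon^\infty\Phi(h,g_h(t))f(t+h)\frac{dh}h$$
*are bounded on $L^2(\mathbb R)$. The bound depends only on $G$, $\operatorname{Lip}\gamma$ and the bounds for $\Phi$.*

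*Proof.* The function $g_h(t)$ is bounded, and its Euclidean derivatives are $O(1/h)$. So the kernel satisfies the standard estimates. The transposed operator has the same form after reversing $\gamma$ and replacing $p$ by $p^{-1}$. By (T1), it suffices to prove
$$\int_I\Big|\int\chi(h)\Phi(h,g_h(t))\frac{dh}h\Big|\,dt\lesssim|I|\tag{3.1}$$
for intervals $I$ and functions $0\le\chi\le1$ compactly supported in $(0,C|I|]$. Let $u=\pi\circ\gamma$, so that $\gamma^{-1}\gamma'=u'$. Let $w=u'1_{I'}$, where $I'$ is a fixed enlargement of $I$ containing all the intervals $[t,t+h]$ involved.

*Linearization.* Fix $t$ and $h$. For $\tau\in[0,1]$ put
$$m=m_h(t)=\int_0^1w(t+\tau h)\,d\tau,\qquad e(\tau)=\int_0^\tau\big(w(t+\tau'h)-m\big)\,d\tau'.$$
Let $\vartheta=\vartheta(t,h)=\|e\|_{H^{3/4}(0,1)}$, so $\vartheta\lesssim1$. For the input $w(t)=e^{i\xi t}$, this norm is $\lesssim\min(|h\xi|,|h\xi|^{-1/4})$. Plancherel's theorem therefore gives
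$$\int_0^\infty\!\!\int_{\mathbb R}\vartheta(t,h)^2\,dt\,\frac{dh}h\lesssim\|w\|_2^2\lesssim|I|.\tag{3.2}$$

The curve $\zeta(\tau)=\delta_{1/h}(\gamma(t)^{-1}\gamma(t+\tau h))\cdot(-\tau m)$ satisfies
$$\zeta^{-1}\zeta'=y',\qquad\text{where }\ y(\tau)=\int_0^\tau\exp(\tau'\operatorname{ad}m)\,e'(\tau')\,d\tau'.$$
In exponential coordinates this reads $\zeta'=y'+B(\zeta)y'$. Here $B$ is polynomial, $B(0)=0$, and each layer of $B(\zeta)y'$ involves only lower layers of $\zeta$.

The space $H^{3/4}(0,1)$ is an algebra of continuous functions, and its elements are multipliers of $H^{-1/4}(0,1)$. Thus $\|\int_0^\cdot f_1f_2'\|_{H^{3/4}}\lesssim\|f_1\|_{H^{3/4}}\|f_2\|_{H^{3/4}}$. It follows that $\|y\|_{H^{3/4}}\lesssim\vartheta$. Induction on the layers gives $\|\zeta\|_{H^{3/4}}\lesssim\vartheta$, and then $|\zeta(1)-y(1)|\lesssim\vartheta^2$. Moreover,
$$y(1)=\sum_{i=1}^{s-1}\frac{(\operatorname{ad}m)^i}{i!}\Lambda_h^iw(t),\qquad\Lambda_h^iw(t)=\int_0^1\Big(\tau^i-\frac1{i+1}\Big)w(t+\tau h)\,d\tau.$$
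Since $g_h(t)=\zeta(1)\cdot m$ and $\Phi(h,m)=0$, Taylor's formula gives
$$\chi(h)\Phi(h,g_h(t))=\sum_i\Psi^i(h,m_h(t))\,\Lambda^i_hw(t)+O(\vartheta^2).$$
The linear forms $\Psi^i(h,m)$ are bounded and Lipschitz for $|m|\le\|w\|_\infty$, uniformly in $h$. The error term is controlled by (3.2).

*The linear terms.* Fix $i$ and $\theta\in[1,2)$. Let $\Psi_j,m_j,\Lambda_j$ correspond to $h=\theta2^j$. It suffices to bound $\sum_j\Psi_j(m_j)\Lambda_jw$ in $L^1(I)$, uniformly in $\theta$.

Let $\mathbb E_j$ average over the intervals $\theta2^j[a,a+1)$, $a\in\mathbb Z$, and let $\Delta_j=\mathbb E_{j-1}-\mathbb E_j$. Write $m_j=A_jw$. The kernels of $A_j$ and $\Lambda_j$ are dilates of compactly supported functions of bounded variation, with integrals $1$ and $0$ respectively. Hence we have the standard $L^2$ operator bounds
$$\|\Lambda_j\Delta_l\|+\|\Delta_l\Lambda_j\|+\|(A_j-\mathbb E_j)\Delta_l\|\lesssim2^{-|j-l|/2}.$$
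For $l\le j$ these follow from the mean zero of Haar functions. For $l>j$ they follow because only the $O(2^j)$-neighbourhoods of the jumps contribute. Consequently, for $a\in\mathbb Z$,
$$\sum_j\|\Delta_{j+a}\Lambda_jw\|_2^2\lesssim2^{-|a|/2}|I|,\qquad\sum_j\|m_j-\mathbb E_{j+a}w\|_2^2\lesssim(1+|a|)^2|I|.$$
Now write $\sum_j\Psi_j(m_j)\Lambda_jw$ as
$$\sum_a\sum_j\Psi_j(\mathbb E_{j+a}w)\,\Delta_{j+a}\Lambda_jw+\sum_a\sum_j\big[\Psi_j(m_j)-\Psi_j(\mathbb E_{j+a}w)\big]\Delta_{j+a}\Lambda_jw.$$
For fixed $a$, the terms of the first inner sum are martingale differences, so that sum has $L^2$ norm $\lesssim2^{-|a|/4}|I|^{1/2}$. By Cauchy–Schwarz, the second inner sum has $L^1$ norm $\lesssim(1+|a|)2^{-|a|/4}|I|$. Summing over $a$ proves (3.1). ∎

## 4. Theorem A: (a) implies (c) and (b)

Assume (a). Each cube $R$ contains a compact set $F=f(A)$ with $\mu(F)\gtrsim\mu(R)$, where $A\subset\mathbb R^k$ and $f$ is uniformly bi-Lipschitz. Extend $\pi\circ f$ to a Lipschitz map $u:\mathbb R^k\to V_1$. The map $f$ itself need not extend. However, its restriction to any line extends to a Lipschitz curve, because $G$ is geodesic.

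**Proof of (c).** For distinct $a,b\in A$ write $p=f(a)^{-1}f(b)$ and $h=|b-a|$. Choose $\chi\in C_c^\infty(0,\infty)$ so that always $\chi(\|p\|/h)=1$. Then
$$K(p)=N(b-a,\,u(b)-u(a))+h^{-k}\Phi(h,\delta_{1/h}p),$$
where
$$N(\xi,v)=K(v)\chi(|v|/|\xi|),\qquad\Phi(h,g)=h^k\big[K(\delta_hg)\chi(\|g\|)-K(h\pi g)\chi(|\pi g|)\big].$$
The function $N$ is an odd $k$-kernel on $\mathbb R^k\times V_1$. It is therefore bounded on the graph of $u$.

The function $\Phi$ satisfies the hypotheses of Proposition 3. In polar coordinates $b=a+h\theta$ we have $h^{-k}db=\frac{dh}h\,d\theta$. For each $\theta$, apply Proposition 3 on every line parallel to $\theta$, to functions supported in $A$. Fubini's theorem and integration in $\theta$ show that the second kernel is bounded on $L^2(A)$.

Thus $K$ is bounded on $L^2(\mu|_F)$, and the same holds for $K(p^{-1})$. Lemma 2 with $\sigma=\mu$, followed by (T1), proves (c).

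**Proof of (b).** The $k$-kernel $\nu^2/\|\cdot\|^k$ vanishes on $V_1$. Testing it on $1_B$ shows that **(c) implies (1.1)**.

Put $\rho(y)=d(y,F)$, and choose measurably $a(y)\in A$ with $d(y,f(a(y)))=\rho(y)$. For an affine map $\ell:\mathbb R^k\to V_1$,
$$\operatorname{dist}(\pi y,\ell(\mathbb R^k))\lesssim\rho(y)+\operatorname{avg}_{B(a(y),\rho(y))}|u-\ell|,$$
where the average is a point value if $\rho(y)=0$. The set $\{y:|a(y)-a_0|\le r,\ \rho(y)\le r\}$ has diameter $O(r)$. So the image of $\mu$ under $y\mapsto(a(y),\rho(y))$ is a Carleson measure on the closed upper half-space. Carleson's embedding theorem gives, for $x=f(a)$,
$$\beta_k(x,r)^2\lesssim r^{-k-2}\inf_\ell\int_{B(a,Cr)}|u-\ell|^2+r^{-k-2}\int_{B(x,r)}\rho^2\,d\mu.$$

Integrate against $d\mu(x)\frac{dr}r$ over $F\times(0,Cr_R)$. The first term contributes $O(r_R^k)$ by Dorronsoro's theorem [Do]. So does the second, by Fubini's theorem, because $\rho\le r$ on $B(x,r)$. Hence $\int_0^{Cr_R}\beta_k(x,r)^2\frac{dr}r\lesssim1$ on half of $F$.

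Apply Lemma 1 to the functions equal to $\inf_{x\in Q}\beta_k(x,4r_Q)^2$ on each $Q\in\mathcal D_j$. Up to a constant, these dominate $\beta_k(\cdot,r)^2$ for $2^j\le r\le2^{j+1}$. Thus $\beta_k^2$ is Carleson. ∎

## 5. Theorem A: each of (b) and (c) implies (a)

Under either hypothesis, (1.1) holds. Fix a ball $B$ centred on $E$, of radius $R\le\operatorname{diam}E$. All constants below are independent of $B$.

**Step 1: $\pi$ is bi-Lipschitz on a big piece.** We use a random version of the coding argument of Jones [Jo2].

Call $(x,y)\in E^2$ *bad* if $|\pi x-\pi y|<\frac14\|x^{-1}y\|$. Let $Z_j$ be the set of $x$ that belong to a bad pair with $2^j\le d(x,y)<2^{j+1}$. By homogeneity and compactness, $\nu(x'^{-1}y')\gtrsim1$ whenever $x',y'$ are within $c2^j$ of such $x,y$. Taking a $2^j$-net in each $Z_j\cap B$, we deduce from (1.1) that
$$\sum_{2^j\le2R}\mu(Z_j\cap B)\lesssim R^k.$$
So on half of $E\cap B$, each point lies in at most $N_0\lesssim1$ of these sets.

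For each $j$, partition $E$ into Borel sets of diameter less than $2^j$. Colour them with $M_0\lesssim1$ colours, so that distinct sets of the same colour are more than $2^{j+1}$ apart. Choose one colour for each $j$, independently and uniformly. Keep $x\in E\cap B$ if it has the chosen colour at every level $j$ with $2^j\le 2R$ and $x\in Z_j$.

No two retained points form a bad pair, and the expected retained measure is at least $\frac12M_0^{-N_0}\mu(B)$. We obtain a compact set $F\subset E\cap B$ with
$$\mu(F)\gtrsim R^k,\qquad|\pi x-\pi y|\ge\tfrac14\|x^{-1}y\|\quad(x,y\in F).\tag{5.1}$$

**Step 2: a Euclidean model.** We complete $\pi(F)$ to a regular set by adding discs; compare [NToV].

Let $\rho=d(\cdot,F)$. Partition $E\setminus F$ into the maximal cubes $W_i$ with $d(W_i,F)\ge r_{W_i}=:r_i$. Then $\rho\approx r_i$ on $W_i$. By (5.1),
$$|\pi x-\pi y|\ge c\,d(x,y)-C(\rho(x)+\rho(y))\qquad(x,y\in E).\tag{5.2}$$
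Choose numbers $\theta_i$ from a fixed finite subset of $[1,\frac32]$, so that distinct cubes with $r_i=r_j$ and $d(W_i,W_j)\le C_1r_i$ receive different numbers. Here $C_1$ is a large constant. In $V_1\times\mathbb R^k\times\mathbb R$, let
$$D_i=\{\pi x_{W_i}\}\times B^k(0,r_i)\times\{\theta_ir_i\}.$$
For $i\ne j$ we have $\operatorname{dist}(D_i,D_j)\gtrsim r_i+r_j$. This follows from the last coordinate, unless the cubes have equal size and are far apart, in which case it follows from (5.2).

Define $\Theta x=(\pi x,0,0)$ on $F$. On $W_i$, let $\Theta$ be a Borel map into $D_i$ that sends $\mu|_{W_i}$ to a multiple of Lebesgue measure. Then $|\Theta x-(\pi x,0,0)|\lesssim\rho(x)$. Unless $x$ and $y$ lie in the same $W_i$, the separation of the discs and (5.2) give
$$|\Theta x-\Theta y|\approx d(x,y)+\rho(x)+\rho(y).\tag{5.3}$$

The measure $\sigma=\Theta_\#\mu$ is $k$-regular. Indeed, for $r\le c\rho(x)$ the ball $B(\Theta x,r)$ sees only one disc. For $r\ge c\rho(x)$ its preimage is contained in $B(x,Cr)$. For $r\ge C\rho(x)$ its preimage contains $E\cap B(x,cr)$.

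We show next that $\sigma$ satisfies one of the hypotheses of (DS). Half of $\Theta(F)$ is then bi-Lipschitz to a subset of $\mathbb R^k$. Since $\Theta|_F$ is bi-Lipschitz and $\Theta^{-1}(\Theta F)=F$, this proves (a).

**Step 3, assuming (b).** The Euclidean coefficient $\beta^\sigma_k(\Theta x,r)$ vanishes for $r\le c\rho(x)$. For larger $r$ we have $\rho\lesssim r$ on $B(x,Cr)$, and
$$\beta_k^\sigma(\Theta x,r)^2\lesssim\beta_k(x,Cr)^2+r^{-k-2}\int_{B(x,Cr)}\rho^2\,d\mu.$$
The last term, restricted to $r\geq c\rho(x)$, is Carleson by Fubini's theorem. With the above description of preimages of balls, it follows that $(\beta_k^\sigma)^2$ is Carleson.

**Step 3, assuming (c).** Let $N$ be an odd Euclidean $k$-kernel. Put $K(p)=N(\pi p,0,0)\chi(|\pi p|/\|p\|)$, where $\chi$ is smooth, vanishes near $0$, and equals $1$ on $[\frac18,\infty)$. Then $K$ is an odd $k$-kernel on $G$. If $x$ and $y$ do not lie in the same $W_i$, then
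$$\big|N(\Theta y-\Theta x)-K(x^{-1}y)1_{d(x,y)>\rho(x)}\big|\lesssim\frac{\rho(x)+\rho(y)}{(d(x,y)+\rho(x)+\rho(y))^{k+1}}.$$
When $\rho(x)+\rho(y)\le c\,d(x,y)$, the cutoff equals $1$ by (5.1), and this is the mean value theorem. Otherwise it follows from the size estimates and (5.3).

The kernel on the right is bounded on $L^2(\mu)$. Indeed, $\rho(x)(d(x,y)+\rho(x))^{-k-1}$ defines an operator dominated by $M_\mu$, and the remaining part is dominated by its transpose. By (5.3), the term containing $K$, truncated to $|\Theta x-\Theta y|>\epsilon$, is dominated by $T_*+CM_\mu$. Pairs in the same $W_i$ give a direct sum of singular integrals on flat discs. Hence $N$ is bounded on $L^2(\sigma)$. This completes the proof of Theorem A. ∎

**Proof of Corollary A′.** In $\mathbb H^n$ we have $\nu(z,t)=|t|/\|(z,t)\|^2$. By Fubini's theorem, (b) says exactly that
$$\gamma(x,r)^2=\beta_k(x,r)^2+r^{-2k-4}\iint_{B(x,r)^2}t(y^{-1}y')^2\,d\mu(y)\,d\mu(y')$$
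is Carleson. Radii $r>\operatorname{diam}E$ contribute harmlessly, so it suffices to show that $\gamma^2\approx\widehat\beta^4$ for the other radii. Rescale so that $r=1$, and write $B=B(x,1)$.

Given $\mathbb V$, write $y=y_{\mathbb V}\tilde y$, where $y_{\mathbb V}$ is the horizontal projection. Then $|\pi\tilde y|=\operatorname{dist}(\pi y,\pi\mathbb V)$, and $\|\tilde y\|\lesssim d(y,\mathbb V)$ by [Ha, Lemma 2.2]. The group law gives $|t(y_1^{-1}y_2)|\lesssim\sum_i(|\pi\tilde y_i|+\|\tilde y_i\|^2)$ on $B\times B$. Thus $\gamma^2\lesssim\widehat\beta^4$.

For the converse we may assume that $\gamma$ is small. By Chebyshev's inequality, after translating a suitable point of $E\cap B$ to $0$, there is a linear $k$-plane $L$ with
$$\int_B\big(\operatorname{dist}(\pi y,L)^2+t(y)^2\big)\,d\mu\lesssim\gamma^2.$$
Let $z_y$ be the projection of $\pi y$ onto $L$. The group law gives $\iint_{B^2}\omega(z_y,z_{y'})^2\lesssim\gamma^2$.

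The form $\int_Bz_y\otimes z_y\,d\mu$ is uniformly positive on $L$ when $\gamma$ is small. Otherwise a weak limit would be a nonzero measure with $k$-growth, supported on a horizontal subgroup of dimension less than $k$, which is impossible. Hence $|\omega|_L|\lesssim\gamma$.

The map $(e_i)\mapsto(\omega(e_i,e_j))_{i<j}$ is a submersion on linearly independent frames. So there is an isotropic $k$-plane $L_0$ at angle $O(\gamma)$ from $L$. Since $d(y,L_0)^4\lesssim\operatorname{dist}(\pi y,L_0)^2+t(y)^2$ on $B$, we get $\widehat\beta^4\lesssim\gamma^2$. ∎

## 6. Cancellation on vertical graphs

From now on $G=\mathbb H^n$ and $n+2\le k\le2n+1$. A subspace $W\subset\mathbb R^{2n}$ of dimension $k-2\ge n$ has an isotropic complement $V$ (see [FSS]). By compactness we may choose $V$ uniformly transverse to $W$. Fix such a splitting and write $\pi p=v(p)+w(p)$. Let $w_1,\dots,w_{k-2}$ be the coordinates of $w$ in an orthonormal basis $(e_i)$ of $W$.

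The map $\Pi(p)=p\cdot(-v(p))\in W\times\mathbb R$ labels the cosets $pV$. A closed set meeting every coset exactly once carries a canonical measure, obtained by lifting Lebesgue measure through $\Pi$. Sliding along cosets from one such set to another preserves these measures. So do left translations, because $q\mapsto\Pi(pq)$ has Jacobian $1$ on $W\times\mathbb R$.

For a linear map $A:W\to V$, let $\ell_A=v-Aw$. This is a homomorphism from $\mathbb H^n$ to $V$. Its kernel $P_A$ is a vertical subgroup, whose canonical measure is the Haar measure $\lambda_A=dw\,dt$. A *height function of slope $A$* is a function $h=\ell_A-c$ with $c\in V$.

By a *graph* we mean a closed set $\Gamma$ that meets every coset once and satisfies $|v(p)-v(q)|\le\frac12d(p,q)$ for $p,q\in\Gamma$. Let $\sigma$ be its canonical measure. On $\Gamma$ we have $d(p,q)\approx\|\Pi(p^{-1}q)\|$. Hence $\sigma$ is $k$-regular, and affine functions $a$ of $w$ satisfy
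$$r^{-k}\int_{B(p,r)}|a|^2d\sigma\approx|a(p)|^2+r^2|\nabla a|^2\qquad(p\in\Gamma).\tag{6.1}$$
Put
$$b(p,r)^2=\min_h\ r^{-k-2}\int_{B(p,r)}|h|^2\,d\sigma,$$
with the minimum taken over height functions. By (6.1) and comparison with $v-v(p)$, the minimizer has bounded slope and satisfies $|h(p)|\lesssim r$.

For $f\in C_c^\infty(\mathbb H^n)$ write
$$f_{(r)}=r^{-k}f\circ\delta_{1/r},\qquad U[f](p)=\int f(p^{-1}y)\,d\sigma(y).$$

**Proposition 4.** *Let $0<\varepsilon\le1$. Suppose that $\int_0^R\int_{B(p,R)}b^2\,d\sigma\frac{dr}r\le\varepsilon^2R^k$ for all $p\in\Gamma$ and $R>0$. Let $(f^j)$ be a bounded family in $C_c^\infty$, supported in a fixed ball, such that $\int f^jd\lambda_A=0$ for all $A$. Then*
$$\int_B\Big|\sum_{j=i}^lU\big[f^j_{(2^j)}\big]\Big|\,d\sigma\lesssim\varepsilon\,\sigma(B)$$
*for all $i\le l$ and all balls $B$ centred on $\Gamma$ of radius at least $2^l$.*

*Proof.* In Steps 1–3 we work at unit scale.

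**Step 1: linearization.** Let $X\varphi$ be the $V$-valued gradient of $\varphi$ along the left-invariant fields of $V$. For a large constant $C_0$, put
$$e(p,A)^2=\int_{B(p,C_0)}|\ell_A(p^{-1}y)|^2\,d\sigma(y).$$
Suppose $|A|\lesssim1$ and $d(p,\Gamma)\lesssim1$. With $q=p^{-1}y$, the map $y\mapsto q\cdot(-\ell_A(q))$ sends $\sigma$ to $\lambda_A$. If $y\in\Gamma$ and $qV$ meets a fixed ball, then $d(p,y)\lesssim1$ by the graph condition. Taylor's formula along $qV$ therefore gives, for test functions $\varphi$ supported in a fixed ball,
$$U[\varphi](p)=\int\varphi\,d\lambda_A+O(e(p,A)),\tag{6.2}$$
$$U[\varphi](p)=\int\varphi\,d\lambda_A+U[\ell_A\cdot X\varphi](p)+O(e(p,A)^2).\tag{6.3}$$

The Carleson hypothesis implies $b\lesssim\varepsilon$ everywhere. Fix $p\in\Gamma$, and let $h_r$ be the minimizer for $b(p,r)$. By (6.1), $|h_r(p)-h_{r/2}(p)|\lesssim\varepsilon r$. Since $h_r(p)\to0$ as $r\to 0$, we get $|h_r(p)|\lesssim\varepsilon r$. So $e(p,A)\lesssim\varepsilon$ for some bounded $A$. By (6.2) and rescaling,
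$$|U[\varphi_{(r)}]|\lesssim\varepsilon\ \text{ on }\Gamma,\quad\text{if }\int\varphi\,d\lambda_A=0\text{ for all }A.\tag{6.4}$$

**Step 2: a divergence.** Let $f$ be one of the $f^j$, and let $D\varphi=\varphi_{(2)}$. As in Richardson extrapolation, we combine dilates to cancel moments. Set
$$f^\circ=(1-\tfrac12D)(1-\tfrac14D)f,\qquad f^*=(1-2D)f^\circ,\qquad f'=\int_1^2f^\circ_{(r)}\,dr,\qquad\psi=Xf'.$$
Give $t$ degree $2$. We claim that
$$\int\psi\,\mathsf P\,d\lambda_A=0\quad\text{for all }A\text{ and all homogeneous polynomials }\mathsf P(w,t)\text{ of degree }1,2,3.\tag{6.5}$$
The measure $\lambda_{A+A'}$ is the image of $\lambda_A$ under $q\mapsto q\cdot(A'w(q))$. Differentiating $\int f\,d\lambda_A=0$ in $A$ thus gives $\int w_iXf\,d\lambda_A=0$. For $\mathsf P$ of degree $m$ we have $\int\mathsf P\,X(f_{(r)})\,d\lambda_A=r^{m-1}\int\mathsf P\,Xf\,d\lambda_A$. So the moments of degree $1$ remain zero, and the two factors defining $f^\circ$ remove those of degrees $2$ and $3$. This proves (6.5).

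Let $\mathcal E=z\cdot\nabla_z+2t\partial_t$. Integrating $\partial_r(rf^\circ_{(r)})$ over $[1,2]$ gives $f^*=(\mathcal E+k-1)f'$. Since $X\mathcal E=(\mathcal E+1)X$, we obtain
$$Xf^*=(\mathcal E+k)\psi.$$

For $1\le i\le k-2$, let $Y_i^A$ be the left-invariant field generated by $e_i+Ae_i$, and let $\xi_i=w_i$. Let $Y_0^A=\partial_t$ and $\xi_0=2t$. These fields span the Lie algebra of $P_A$. A tilde denotes the corresponding right-invariant field. Since $\omega(z,z)=0$,
$$\mathcal E=\ell_A\cdot\tilde X+\sum_i\xi_i\tilde Y_i^A.$$
Also $\sum_i\tilde Y_i^A\xi_i=k$ and $\tilde Y_i^A\ell_A=0$. Therefore
$$\ell_A\cdot Xf^*=\sum_i\tilde Y_i^A(\xi_i\,\ell_A\cdot\psi)+O(|\ell_A|^2),$$
with an error supported in a fixed ball. For every left-invariant field $Y$ we have $U[\tilde Y\varphi]=-YU[\varphi]$. Since $\int f^*d\lambda_A=0$, (6.3) becomes
$$U[f^*]=-\sum_iY_i^AG_i^A+O(e(\cdot,A)^2),\qquad G_i^A:=U[\xi_i\,\ell_A\cdot\psi].\tag{6.6}$$

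We need two estimates for the flux $G_i^A$. At points within bounded distance of $\Gamma$, and for any left-invariant field $Z$ of norm $O(1)$,
$$|G_i^A|+|ZG_i^A|+|ZY_i^AG_i^A|\lesssim e(\cdot,A),\tag{6.7}$$
$$|G_i^A-G_i^{A'}|\lesssim|A-A'|\,e(\cdot,A).\tag{6.8}$$
By (6.2), it suffices to check that the corresponding test functions have zero integral against $\lambda_A$.

* The function $\xi_i\ell_A\cdot\psi$ vanishes on $P_A$.
* Its derivative in a direction of $V$ equals a component of $\xi_i\psi$ on $P_A$, so (6.5) applies.
* A product of invariant derivatives containing one tangent to $P_A$ integrates to zero. The order is immaterial, because commutators are multiples of $\partial_t$.
* The test function in (6.8) is $\xi_i\,((A'-A)w)\cdot\psi$, so (6.5) applies again.

**Step 3: atoms.** Let $x$ range over a maximal $1$-separated subset of $\Gamma$. Take smooth functions $\eta_x$ supported in $B(x,3)$, with uniformly bounded left-invariant derivatives and with $\sum_x\eta_x=1$ near $\Gamma$. Let $B_x=B(x,C)$, with $C$ large. Let $h_x$ be the minimizer for $b_x=b(x,C)$, and let $A_x$ be its slope.

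Since $\ell_{A_x}(p^{-1}y)=h_x(y)-h_x(p)$, we have
$$e(p,A_x)\lesssim b_x+|h_x(p)|\qquad(p\in B(x,3)).$$
By (6.1), $|A_x-A_{x'}|\lesssim b_x+b_{x'}$ when $d(x,x')\le6$. Define
$$a_x=-\sum_iY_i^{A_x}\big(\eta_xG_i^{A_x}\big),\qquad\mathrm{Err}=\sum_x1_{B_x}\big(b_x^2+|h_x|^2\big).$$
By (6.6), on $\Gamma$,
$$\sum_xa_x=U[f^*]-\sum_{x,i}(Y_i^{A_x}\eta_x)\,G_i^{A_x}+O(\mathrm{Err}).$$
At a given point, replace all the slopes occurring in the double sum by one of them. By (6.7) and (6.8) this costs $O(\mathrm{Err})$. The resulting sum vanishes, because $\sum_x\eta_x=1$ near $\Gamma$.

Now slide onto the plane $\{h_x=0\}$ by setting $\bar a_x(p)=a_x(p\cdot(-h_x(p)))$ for $p\in\Gamma$. This function is supported in $B_x$. On the plane, $a_x$ is a sum of tangential derivatives of compactly supported functions. Sliding preserves measure, so
$$\int\bar a_x\,d\sigma=0.$$
By (6.7), $a_x$ and its first left-invariant derivatives are $O(b_x+|h_x|)$ everywhere. After translating $x$ to $0$, the sliding map is smooth, with bounded derivatives on bounded sets. Hence
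$$|\bar a_x|+\operatorname{Lip}\bar a_x\lesssim b_x,\qquad|a_x-\bar a_x|\lesssim1_{B_x}|h_x|(b_x+|h_x|).$$
We have proved that
$$U[f^*]=\sum_x\bar a_x+O(\mathrm{Err})\quad\text{on }\Gamma.\tag{6.9}$$
The term of $\mathrm{Err}$ indexed by $x$ has integral $O(b_x^2)$.

**Step 4: summation.** Rescale (6.9) to each scale $2^j$ not exceeding the radius of $B$. We may use any member of the family $(f^j)$ at each scale. Keep only the terms whose supports meet $B$. The Carleson hypothesis gives $\sum_{j,x}b_{j,x}^22^{jk}\lesssim\varepsilon^2\sigma(B)$. So the errors have total $L^1$ norm $O(\varepsilon^2\sigma(B))$.

For $j\le j'$, mean zero and the Lipschitz bound give
$$|\langle\bar a_{j,x},\bar a_{j',x'}\rangle|\lesssim2^{j-j'}b_{j,x}b_{j',x'}2^{jk},$$
and the inner product vanishes unless $d(x,x')\lesssim2^{j'}$. Thus $\|\sum\bar a_{j,x}\|_2^2\lesssim\varepsilon^2\sigma(B)$. Scales larger than the radius of $B$ can be estimated one at a time by (6.4). It follows that, for each $m\in\mathbb Z$,
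$$\int_B\Big|\sum_{j=i}^lU\big[(f^j)^*_{(2^{j+m})}\big]\Big|\,d\sigma\lesssim(1+|m|)\,\varepsilon\,\sigma(B).$$

Finally, the reciprocal of $(1-2\zeta)(1-\frac12\zeta)(1-\frac14\zeta)$ has a Laurent series $\sum c_m\zeta^m$ on $|\zeta|=1$, with $|c_m|\lesssim2^{-|m|}$. The sequence $U[f_{(2^m)}](p)$ is bounded in $m$. Hence
$$U[f_{(2^j)}]=\sum_mc_m\,U[f^*_{(2^{j+m})}].$$
Summing the previous estimate against $|c_m|$ proves the proposition. ∎

Let $K$ be balanced. Apply Proposition 4 to $f^j=2^{jk}K_j\circ\delta_{2^j}$, and likewise to $K(p^{-1})$. By (T1), **balanced kernels are bounded on $L^2(\sigma)$** for every graph as in Proposition 4.

## 7. Proof of Theorem B

We follow the stopping-time scheme of [DS1, Ha] and the summation argument of [Se]. The graphs are built as level sets, as in [Vi]. Proposition 4 is used twice: to control the rotation of planes, and to bound the operator.

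**Step 1: planes.** For a cube $Q$ of $E$, write $3Q=B(x_Q,3r_Q)$ and $\beta_Q=\beta_{k-2}(x_Q,3r_Q)$. Let $L_Q$ be an optimal $(k-2)$-plane. The hypothesis gives
$$\sum_{Q\subset R}\beta_Q^2\,\mu(Q)\lesssim\mu(R).$$
If $\beta_Q$ is small enough, every affine function $a$ on $\mathbb R^{2n}$ satisfies
$$\sup_{L_Q\cap B(\pi x_Q,Cr_Q)}|a|\ \lesssim_C\ \frac1{\mu(Q)}\int_Q|a\circ\pi|\,d\mu+|\nabla a|\,\beta_Qr_Q.\tag{7.1}$$

To see this, take $r_Q=1$, $C\geq3$ and $a$ scalar, and let $M$ be the left side. For small $\tau$, the part of the disc where $|a|\le\tau M$ lies within $O(\tau)$ of a $(k-3)$-plane. The points of $Q$ that project within $O(\tau)$ of that plane are covered by $O(\tau^{-(k-3)-2})$ balls of radius $O(\tau)$. They therefore have measure $O(\tau)$. The points with $\operatorname{dist}(\pi y,L_Q)>\tau$ have measure $O(\beta_Q^2/\tau^2)$. So, for a fixed small $\tau$ and half of the points $y\in Q$, we have $|a|\ge\tau M$ at the point of $L_Q$ nearest to $\pi y$. This gives (7.1).

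In particular, suppose that $Q'\subset3Q$, $r_{Q'}\approx r_Q$, and $\beta_Q,\beta_{Q'}\le\varepsilon$. Then the two planes are $O(\varepsilon r_Q)$-close near $\pi x_Q$, and their angle is $O(\varepsilon)$.

**Step 2: stopping.** We will choose $\alpha$ small, and then $\varepsilon\ll\alpha^2$. In Steps 2–5, implicit constants do not depend on $\alpha$ or $\varepsilon$.

Given $R\in\mathcal D_l$, stop at the maximal cubes $Q\subset R$ for which
$$\text{(I)}\quad\sum_{Q\subset Q'\subset R}\beta_{Q'}^2>\varepsilon^2\qquad\text{or}\qquad\text{(II)}\quad\angle(L_Q,L_R)>\alpha.$$
A stopping cube has *type I* if (I) holds, and *type II* otherwise. Let $\mathcal S=\mathcal S(R)$ consist of the subcubes of $R$ contained in no stopping cube, together with the stopping cubes of type II. In Steps 2–5 we assume $\mathcal S\ne\emptyset$.

Let $W$ be the direction of $L_R$, and choose $V$ as in §6. By Step 1, every $L_Q$ with $Q\in\mathcal S$ makes angle at most $2\alpha$ with $W$. So it is the zero set of a height function $h_Q=v-a_Q$, where $a_Q$ is an affine function of $w$ with slope $|A_Q|\lesssim\alpha$. We have $A_R=0$, and $|A_Q|\gtrsim\alpha$ for cubes of type II.

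Suppose that $Q,Q'\in\mathcal S$ have comparable sizes and are at distance $O(r_Q)$. Passing through boundedly many ancestors gives
$$|A_Q-A_{Q'}|\lesssim\varepsilon,\qquad|a_Q-a_{Q'}|\lesssim\varepsilon r_Q\ \text{ on }B(x_Q,Cr_Q).\tag{7.2}$$

**Step 3: the graph.** Let $\rho(p)=\inf_{Q\in\mathcal S}(d(p,Q)+r_Q)$. This function is $1$-Lipschitz, and $\{\rho=0\}\subset E$. Whenever $r>0$ and $\rho(p)\lesssim r\lesssim r_R$, there is $Q\in\mathcal S$ with $r_Q\approx r$ and $d(p,Q)\lesssim r$.

Take a smooth Whitney partition of unity $(\eta_i)$ on $\{\rho>0\}\subset\mathbb H^n$. It is subordinate to boundedly overlapping balls $B_i$ of radii $r_i$, with $\rho\approx r_i$ on $B_i$. If $r_i\le r_R$, choose $Q_i\in\mathcal S$ with $r_{Q_i}\approx r_i$ and $d(Q_i,B_i)\lesssim r_i$. Otherwise put $Q_i=R$. Define $g:\mathbb H^n\to V$ by
$$g=\sum_i\eta_i\,a_{Q_i}\ \text{ on }\{\rho>0\},\qquad g=v\ \text{ on }\{\rho=0\}.$$
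Summing (7.2) along chains of ancestors gives
$$|g-a_Q|\lesssim_C\varepsilon r_Q\ \text{ on }B(x_Q,Cr_Q)\quad(Q\in\mathcal S),\qquad|g-a_R|\lesssim\varepsilon r_R\ \text{ on }\mathbb H^n.\tag{7.3}$$
At a point $p$ with $\rho(p)=0$ we use here that $a_{Q'}(p)\to v(p)$ along cubes $Q'\in\mathcal S$ with $d(p,Q')\lesssim r_{Q'}\to0$. Far from $R$ we simply have $g=a_R$.

Differentiating $g-a_{Q_i}=\sum_{i'}\eta_{i'}(a_{Q_{i'}}-a_{Q_i})$ on $B_i$ gives
$$|\nabla_{\mathbb H}g|\lesssim\alpha,\qquad|\nabla_{\mathbb H}^2g|\lesssim\varepsilon/\rho\qquad\text{on }\{\rho>0\}.\tag{7.4}$$
Thus $g$ is $C\alpha$-Lipschitz: use (7.4) when $d(p,q)\le\rho(p)/2$, and otherwise use (7.3) at scale $\min(d(p,q),r_R)$. Fix $\alpha$ so that $\operatorname{Lip}g\le\frac12$ and all $|A_Q|\le1$.

Each coset $pV$ is isometric to $V$. By the contraction principle, $\Gamma=\{v=g\}$ meets each coset exactly once, and $d(p,\Gamma)\le2|v(p)-g(p)|$. So $\Gamma$ is a graph. Let $\sigma$ be its measure. By (7.3), each $Q\in\mathcal S$ lies in a ball $B_Q$ centred on $\Gamma$ of radius $Cr_Q$, and
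$$|h_Q|\lesssim_{C'}\varepsilon r_Q\quad\text{on }\Gamma\cap C'B_Q.\tag{7.5}$$

**Step 4: the Carleson constant of $b^2$ on $\Gamma$ is $O(\varepsilon^2)$.** Let $p\in\Gamma$. There are three ranges of $r$.

If $r\ge cr_R$, then $b(p,r)\lesssim\varepsilon r_R/r$ by (7.3).

If $r\le\rho(p)/2$, then (7.4) shows that $g$ is within $O(\varepsilon r^2/\rho(p))$ of its horizontal affine approximation on $B(p,r)$. Since $\operatorname{Lip}g\le\frac12$, we can solve the linearized equation $v=g$ for $v$. This gives $b(p,r)\lesssim\varepsilon r/\rho(p)$.

These two ranges contribute $O(\varepsilon^2)$ to $\int b(p,r)^2\frac{dr}r$.

Now let $\rho(p)/2<r<cr_R$. Choose $Q\in\mathcal S$ with $r_Q\approx r$ and $B(p,Cr)\subset3Q$. We claim that, for $q\in\Gamma\cap B(p,r)$,
$$|h_Q(q)|\lesssim\varepsilon\rho(q)+M_\mu(h_Q1_{3Q})(q).$$
If $\rho(q)=0$, this holds because $q\in E$ and $h_Q$ is continuous. If $q\in B_i$, then $\pi q$ is within $O(\varepsilon r_i)$ of $L_{Q_i}$ by (7.5), and we apply (7.1) to $h_Q$ on $Q_i\subset3Q$. By (2.1) it follows that
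$$b(p,r)^2\lesssim\beta_Q^2+\varepsilon^2r^{-k-2}\int_{B(p,r)}\rho^2\,d\sigma.$$

Integrate over the pairs $(p,r)$ of this range that lie in $B(p_0,r_0)\times(0,r_0)$. The first term contributes at most a constant times
$$\sum_{Q\in\mathcal S,\ Q\subset B(p_0,Cr_0)}\beta_Q^2\,\mu(Q)\lesssim\varepsilon^2r_0^k,$$
because $\sum_{Q\in\mathcal S}\beta_Q^21_Q\le\varepsilon^2$. The second contributes $O(\varepsilon^2r_0^k)$ by Fubini's theorem, because $\rho\le3r$ on $B(p,r)$. Thus Proposition 4 applies to $\Gamma$, with $C\varepsilon$ in place of $\varepsilon$.

**Step 5: the cubes of type II cover at most half of $R$.** Let $f=|v|^2\chi$, where $0\le\chi\in C_c^\infty$ equals $1$ on $B(0,1)$. Then $\int f\,d\lambda_A\approx|A|^2$ for $|A|\le1$. By dilation invariance, $\int(f-f_{(2)})\,d\lambda_A=0$ for every $A$. So Proposition 4 applies to the telescoping sums
$$H_i=U[f_{(2^i)}]-U[f_{(2^l)}]=\sum_{j=i}^{l-1}U\big[(f-f_{(2)})_{(2^j)}\big].$$
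Let $Q\in\mathcal D_i$ have type II. By (6.2), (7.5) and $A_R=0$,
$$H_i=\int f\,d\lambda_{A_Q}+O(\varepsilon)\gtrsim\alpha^2\quad\text{on }\Gamma\cap B_Q.$$
For $i_0<i$, Proposition 4 gives $\int_{B_Q}|H_{i_0}-H_i|\,d\sigma\lesssim\varepsilon\sigma(B_Q)$. Hence $\int_{B_Q}|H_{i_0}|\,d\sigma\gtrsim\alpha^2r_Q^k$.

Take finitely many cubes of type II, and take $i_0$ below all their generations. Select disjoint balls among their $B_Q$ whose triples cover all of them. The total $\mu$-measure of these cubes is then
$$\lesssim\alpha^{-2}\int_{CB_R}|H_{i_0}|\,d\sigma\lesssim\varepsilon\alpha^{-2}\mu(R).$$
Fix $\varepsilon$ so that this is at most $\mu(R)/2$.

**Step 6: conclusion.** Fix $R_0\in\mathcal D_{l_0}$ and call it a *top*. Recursively, declare the children of the stopping cubes of any top to be tops.

For each top $R$, the stopping cubes of type II have total measure at most $\mu(R)/2$. Those of type I have total measure at most $\varepsilon^{-2}\sum\beta_Q^2\mu(Q)$, where the sum runs over $\mathcal S(R)$ and the stopping cubes of type I. These families are disjoint for different tops. Summing generation by generation gives
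$$\sum_{R\text{ top}}\mu(R)\le2\mu(R_0)+2\varepsilon^{-2}\sum_{Q\subset R_0}\beta_Q^2\,\mu(Q)\lesssim\mu(R_0).\tag{7.6}$$

Let $K$ be balanced, and let $R\in\mathcal D_l$ be a top with $\mathcal S(R)\ne\emptyset$. By Step 4 and §6, $K$ is bounded on $L^2(\sigma)$, where $\sigma$ is the measure on the graph of $R$. Form $S_l^*$ from the functions $F_j^\mu$. Lemma 2 gives $\int_{CB_R}(S_l^*)^2d\sigma\lesssim\mu(R)$.

If $x\in Q\in\mathcal S(R)\cap\mathcal D_i$, then $\sum_{j=i}^lF_j^\mu$ oscillates by $O(1)$ on $B_Q$. Therefore
$$\Big|\sum_{j=i}^lF_j^\mu(x)\Big|\lesssim1+M_\sigma(S_l^*1_{CB_R})(x)=:J_R(x).$$
By (2.1), $\int_RJ_R\,d\mu\lesssim\mu(R)$. If $\mathcal S(R)$ is empty, put $J_R=1$.

For $x\in R_0$, split $\sum_{j=i}^{l_0}F_j^\mu(x)$ according to the tops containing $x$. Each top contributes at most one sum of the above form, and at most one further bounded term from a cube of type I. By (7.6),
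$$\int_{R_0}\Big|\sum_{j=i}^{l_0}F_j^\mu\Big|\,d\mu\lesssim\sum_{R\text{ top}}\int_RJ_R\,d\mu\lesssim\mu(R_0).$$
The kernel $K(p^{-1})$ is also balanced, so it satisfies the same estimate. Theorem B now follows from (T1). ∎
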